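\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fK}{\mathfrak K}

\title[Sign-changing Yamabe solutions of large energy]{Sign-changing solutions of arbitrarily large energy for the Yamabe equation in dimensions $n\ge7$}
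\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge7$ and of positive Yamabe type. If $n$ is odd or $n\le10$ we prove, with no further assumption on $g$, that
$$\triangle_gu+c_nS_gu=|u|^{2^*-2}u$$
has sign-changing solutions of arbitrarily large energy. In even dimensions $n\ge12$ we prove the same result when the Weyl tensor vanishes identically, or nowhere vanishes to order $\frac{n-8}2$. It follows that a sign-changing solution exists in every dimension $n\ge7$. The solutions consist of a large number of bubbles that concentrate at a single point. The proof combines a finite-dimensional reduction, uniform in the number of bubbles, with a dichotomy on the vanishing order of the Weyl tensor.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

\subsection{Sign-changing solutions on an arbitrary manifold}

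Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\ge3$. Set $\triangle_g=-\operatorname{div}_g\nabla$, $c_n=\frac{n-2}{4(n-1)}$ and $2^*=\frac{2n}{n-2}$, and let $S_g$ be the scalar curvature. We assume that $(M,g)$ has positive Yamabe type, so that $L_g=\triangle_g+c_nS_g$ is coercive. This paper is about the sign-changing solutions of the Yamabe equation
\begin{equation}\label{Y}
L_gu=|u|^{2^*-2}u\quad\text{in }M.
\end{equation}

Positive solutions are well understood. A minimizing one always exists, the last cases being due to Aubin \cite{Au} and Schoen \cite{Sc}. Except on the round sphere they form a compact set when $n\le24$ (Khuri--Marques--Schoen \cite{KMS}), and this can fail when $n\ge25$ (Brendle \cite{Br2}, Brendle--Marques \cite{BM}). Linear perturbations of \eqref{Y} allow many kinds of blow-up: see Esposito--Pistoia--V\'etois \cite{EPV} and, for towers of bubbles without symmetry in dimensions $n\ge7$, Premoselli \cite{Pr}.

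Much less is known about solutions that change sign. On the round sphere Ding \cite{Di} found such solutions with unbounded energy. Del Pino--Musso--Pacard--Pistoia \cite{dPMPP} later built the \emph{crowns}, made of one bubble and a ring of many bubbles of the opposite sign, and Musso--Wei \cite{MW} studied their non-degeneracy. Multiplicity results on other manifolds rely on symmetries or on isoparametric functions, as in Clapp--Fern\'andez \cite{CF} and Henry \cite{He}. Without such structure, the main result is due to Ammann--Humbert \cite{AH}: there is \emph{one} sign-changing solution if $n\ge11$ and $g$ is not locally conformally flat. Clapp--Pistoia--Tavares \cite{CPT} recovered and extended it. Premoselli--V\'etois \cite{PV2} showed that the underlying minimization problem can have no solution when $n\le10$. Existence and multiplicity on an arbitrary manifold are described as largely open in \cite{CPT,FP}. Our main result is the following.

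\begin{theo}\label{th1}
Let $(M,g)$ be a closed Riemannian manifold of positive Yamabe type and of dimension $n\ge7$. Assume that $n$ is odd or that $n\le10$. Then \eqref{Y} has a sequence $(u_k)_k$ of sign-changing solutions with $\int_M|u_k|^{2^*}dv_g\to+\infty$.
\end{theo}

No symmetry, genericity or non-degeneracy is assumed. In particular the Weyl tensor may vanish on any set and to any order, and the Yamabe minimizers may be degenerate and non-isolated.

\subsection{The vanishing order of the Weyl tensor}

Let $\cW$ be the Weyl tensor of $g$ and let
\begin{equation}\label{defZ}
m=\Big\lfloor\frac{n-5}2\Big\rfloor,\qquad \cZ=\big\{x\in M:\ \nabla^j\cW(x)=0\text{ for }0\le j\le m-2\big\}.
\end{equation}
When $n=7,8$ we have $\cZ=M$. The next result does not depend on the parity of $n$.

\begin{theo}\label{th2}
Let $(M,g)$ be a closed Riemannian manifold of positive Yamabe type and of dimension $n\ge7$. The conclusion of Theorem \ref{th1} holds if $\cZ$ is empty, and it holds if $g$ is locally conformally flat.
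\end{theo}

Together with \cite{AH}, the two theorems settle the existence question in these dimensions.

\begin{cor}
On every closed manifold of positive Yamabe type and of dimension $n\ge7$, equation \eqref{Y} has a sign-changing solution.
\end{cor}

We do not obtain infinitely many solutions when $n\ge12$ is even, $\cW\not\equiv0$ and $\cZ\neq\emptyset$. The obstruction is explained at the end of Section \ref{secII}. We do not treat the dimensions $3\le n\le6$.

\subsection{Strategy of proof and outline of the paper}

We concentrate a crown with $k$ bubbles on its ring at a point of $M$, and take $k$ large. The number of bubbles was used as a parameter by Wei--Yan \cite{WY}, and crowns were used as building blocks by Sun--Wei--Yang \cite{SWY}. We use two constructions.

In \emph{type I} the whole crown is concentrated. A sign-changing profile interacts linearly with the Weyl tensor, as observed by Premoselli--V\'etois \cite{PV1}, and a suitable orientation therefore raises its energy. Each bubble also lowers the energy by a quadratic amount, as in Brendle \cite{Br1}. For a crown the linear term is small. If $\cZ=\emptyset$ the quadratic term overtakes it before the crown is destroyed, and we can maximize over all conformal positions.

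In \emph{type II} one bubble of the ring is replaced by $M$ itself, equipped with a Yamabe minimizer. Seen from that bubble, the rest of the crown is a cluster of size $1/k$. The cluster persists near a point of $\cZ$, and the quadratic term keeps it there.

The main technical point is that the ring has very soft modes. We measure its deformations by their strain and transport the remainder along a Lipschitz vector field that follows the bubbles. This gives estimates that are uniform in $k$.

Section \ref{secN} describes the approximate solutions. Section \ref{secL} contains the linear theory and Section \ref{secNL} the nonlinear reduction. The reduced energy is expanded in Section \ref{secE}. Sections \ref{secI} and \ref{secII} treat the two types and prove the theorems. The Appendix contains four technical lemmas.

\section{Notations and approximate solutions}\label{secN}

From now on $n\ge7$. By \cite{Di} we may assume that $(M,g)$ is not conformal to the round sphere. We let $\gamma=\frac{n-2}2$, so that $2\le m+1\le\gamma-\frac12$, and
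$$f(u)=|u|^{2^*-2}u,\quad F(u)=\frac{|u|^{2^*}}{2^*},\quad \|u\|^2=\int_MuL_gu,\quad E(u)=\frac12\|u\|^2-\int_MF(u).$$
We use conformal covariance to read functions in any conformal metric. The integer $k$ is large and
$$d=\frac{2\pi}k,\qquad \ve=d^{n-2},\qquad \fb=d^{\frac{n+1}2-\frac1n},\qquad\text{so that }\fb^2=\ve d^{3-\frac2n}.$$
The symbols $\lesssim$, $\asymp$, $O$ and $o$ are uniform in $k$ and in all parameters, and $o(1)\to0$ as $k\to\infty$.

\subsection{Conformal normal charts}

For $0<r\le1$ let
\begin{equation}\label{om}
\omega(x,r)=r^2\sup_{B_g(x,r)}|\cW|+r^{m+1}\asymp\sum_{j=0}^{m-2}r^{j+2}|\nabla^j\cW(x)|+r^{m+1}.
\end{equation}
The equivalence is Taylor's formula. It follows that, for $r\le r'$ and $d_g(x,x')\lesssim r$,
\begin{equation}\label{doub}
\Big(\frac{r'}r\Big)^2\omega(x,r)\le\omega(x,r')\lesssim\Big(\frac{r'}r\Big)^{m+1}\omega(x,r),\qquad\omega(x',r)\asymp\omega(x,r).
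\end{equation}
If $\cZ=\emptyset$, then $\omega(x,r)\gtrsim r^m$ and the exponent $m+1$ in \eqref{doub} can be replaced by $m$.

Given $\hat g\in[g]$, a point $x$ and a $\hat g$-orthonormal frame at $x$, Lee--Parker \cite{LP} construct a conformal factor, equal to $1$ to first order at $x$, with the following property. In normal coordinates $\xi$ the new metric is $\exp(h)$, with
$$h(\xi)\xi=0,\qquad h=O(|\xi|^2),\qquad\operatorname{tr}h=O(|\xi|^{2n}).$$
The construction is given by universal formulas in the curvature. It is smooth in the data, commutes with scalings and rotations, and is trivial for a flat metric. We call the result a \emph{normal chart}. Below, $\hat g$ stays in a fixed compact smooth family and all charts have radius $4r_0$, with $r_0$ small and fixed.

We call the normal chart at $x$ the \emph{base chart}. If $\xi_a$ is a point near its origin, corresponding to $x_a\in M$, we repeat the construction at $\xi_a$, starting from the metric $\exp(h)$ and the frame $\exp(-h(\xi_a)/2)$. This gives a \emph{secondary chart}, with coordinates $\Theta_a(\xi)$ and tensor $h_a$. A function $u$ in that chart reads $\Lambda_a\,u\circ\Theta_a$ in the base chart.

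\begin{lemme}\label{charts}
(i) Let $h$ be the tensor of a normal chart centred at $x'$, and let $H$ be its Taylor polynomial of degree $m$. Then $|H(r\,\cdot)|+r^{m+1}\asymp\omega(x',r)$, and $|h|\lesssim\omega(x',r)$ on $B(0,r)$.

(ii) If $|\xi|,|\xi_a|\le r$, then $|\Lambda_a(\xi)-1|+|D\Theta_a(\xi)-\mathrm{Id}|\lesssim\omega(x,r)$.

(iii) The bounds on $h$, $h_a$, $\Lambda_a$ and $D\Theta_a$ can be differentiated with respect to the variable and to the centre $\xi_a$. Each derivative costs a factor $1/r$.
\end{lemme}

The proof is in the Appendix.

\subsection{The crown}

The positive solutions of \eqref{Y} on $\Sn$ are
$$U_{q,\lambda}=c_0\Big(\frac{\lambda}{\lambda^2+\frac14(1-\lambda^2)|\cdot-q|^2}\Big)^\gamma,\qquad c_0=\Big(\frac{n(n-2)}4\Big)^{\gamma/2}.$$
They all have the same energy $E_*$. In $\RR^n$ they become $c_0\big(2\mu/(\mu^2+|\cdot-\xi|^2)\big)^\gamma$, the bubble of centre $\xi$ and scale $\mu$.

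Let $p_j=(\cos jd,\sin jd,0)$ for $j\in\mathbb Z/k\mathbb Z$, and let $\mathbf t_j$ be the unit tangent to this circle at $p_j$. For $y=(\alpha_j,\beta_j,\tau_j)_j\in(\RR\times\RR\times\RR^{n-1})^k$ set $\eta_j=d(\beta_j\mathbf t_j+(0,0,\tau_j))$ and
$$\|y\|^2=\sum_j\Big(\alpha_j^2+|\beta_{j+1}-\beta_j|^2+|\tau_{j+1}-\tau_j|^2+|\eta_j|^2\Big).$$
Let $\cY$ be the subspace where $\sum\beta_j=0$ and $\sum e^{\sqrt{-1}jd}\tau_j=0$. These conditions remove exactly the infinitesimal rotations. We always take $y\in\cY$ with $\|y\|\le2d$.

Interpolate the $\eta_j$ smoothly along the circle with a partition of unity at scale $d$. Extend the result as a function of the angle, and cut it off at a fixed distance from the circle. This gives $X_y:\Sn\to\RR^{n+1}$, linear in $y$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{Xy}
|DX_y|\lesssim\|y\|,\qquad|X_y|\lesssim\sqrt d\,\|y\|,\qquad|X_y(q)-X_y(q')|\lesssim\sqrt{d|q-q'|}\,\|y\|.
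\end{equation}
Let $\Phi_y(q)=(q+X_y(q))/|q+X_y(q)|$. The crown is $\sum_as_aU_a$, where $a\in\{c\}\cup\mathbb Z/k\mathbb Z$ and
$$U_c=c_0,\quad s_c=-1,\qquad U_j=U_{\Phi_y(p_j),\lambda_j},\quad\lambda_j^\gamma=\lambda^\gamma(1+\alpha_j),\quad s_j=1.$$
The number $\lambda\asymp d^2$ is fixed in Proposition \ref{hess}. By \eqref{Xy},
\begin{equation}\label{transp}
|\partial_y^l(U_a\circ\Phi_y)|\lesssim U_a\circ\Phi_y\qquad(l\le2).
\end{equation}

For two Euclidean bubbles let $\sigma_{ab}=(\mu_a^2+\mu_b^2+|\xi_a-\xi_b|^2)/(2\mu_a\mu_b)$ and $\ve_{ab}=\sigma_{ab}^{-\gamma}$. These numbers are conformally invariant. For the crown, $\sigma_{cj}\asymp d^{-2}$ and $\sigma_{ij}\asymp d^{-2}|i-j|^2$, where $|\cdot|$ is the distance in $\mathbb Z/k\mathbb Z$. Thus $\sum_{b\ne j}\ve_{jb}\lesssim\ve$ and $\sum_{b\neq c}\ve_{cb}\lesssim\ve/d$.

Let $\varrho=\lambda+\min_j|\cdot-\Phi_y(p_j)|$ and $S=\sum_aU_a$. Let $\sum'$ denote a sum in which one largest term is omitted, and set
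$$B={\sum}'U_a,\qquad\fr=S^{2^*-2}B,\qquad\fR=S^{2^*-2}B^2+S\,{\sum}'U_a^{2^*-1}.$$
On $\Sn$ we have $B\lesssim1$ and $\sum_jU_j\lesssim(d/\varrho)^{n-2}+(d/\varrho)^{n-3}$. Integrating separately where $\varrho\le d$ and where $\varrho\ge d$, and using $n\ge7$, we find
\begin{equation}\label{basic}
\|\fr\|_{L^{\frac{2n}{n+2}}}\lesssim\fb,\qquad\int\fR\lesssim\ve d,\qquad S^{2^*-2}+\sum_aU_a^{2^*-2}\lesssim\varrho^{-2}.
\end{equation}
Moreover
\begin{equation}\label{hardy}
\int_{\Sn}\varrho^{-2}\vp^2\lesssim\|\vp\|_{H^1(\Sn)}^2.
\end{equation}
This follows from Hardy's inequality for the distance to the circle, together with the local Hardy inequality in each ball $B(\Phi_y(p_j),d/4)$.

\begin{lemme}\label{elem}
Let $0\le W_a\lesssim U_a$ be numbers that depend on parameters, with first and second derivatives $O(W_a)$. Let $\Psi=\sum s_aW_a$ and
\begin{align*}
\cR(W)&=F(\Psi)-\sum_aF(W_a)-\sum_{a\ne b}s_as_bf(W_a)W_b,\\
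G(W,\vp)&=F(\Psi+\vp)-F(\Psi)-\vp\sum_as_af(W_a).
\end{align*}
Then $|\partial^l\cR|\lesssim\fR$ for $l\le2$. For $l\le1$,
$$|\partial^lG|\lesssim\fr|\vp|+S^{2^*-2}\vp^2+|\vp|^{2^*},\qquad|\partial^l\partial_\vp G|\lesssim\fr+S^{2^*-2}|\vp|+|\vp|^{2^*-1}.$$
The bound on $\partial^lG$ holds for $l=2$ after adding $\fR$.
\end{lemme}

\begin{proof}
The right-hand sides increase with each $U_a$, so we may compute them with the $W_a$. If $3B\le S$, one term dominates and $|\Psi|\asymp S$. We then Taylor expand around that term when $|\vp|\le S/8$, and bound each term separately when $|\vp|>S/8$. If $3B>S$, then $\fr\asymp S^{2^*-1}$ and $\fR\asymp S^{2^*}$, and it suffices to use $F\in C^2$.
\end{proof}

\subsection{The background}

Let $\cM$ be the set of positive minimizers of $E$ on $\{u\ne0:E'(u)u=0\}$, and let $\Gamma_0$ be the minimum. By \cite{Au,Sc} we have $\Gamma_0<E_*$, so $\cM$ is non-empty and compact in $C^\infty(M)$.

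Let $Y$ be the span of a large number of the first eigenfunctions of $L_g$. For $v\in\cM$, the form $E''(v)$ is uniformly positive on $Y^\perp$ and negative on $\RR v$. For $\nu$ in the unit sphere of $Y$, near the normalized projections of $\cM$, the implicit function theorem therefore gives a unique $v=v_\nu\in\RR\nu\oplus Y^\perp$ near $\cM$ such that $E'(v)$ vanishes on $\RR\nu\oplus Y^\perp$. It is smooth and positive, and depends analytically on $\nu$.

We identify $\cM$ with the corresponding set of $\nu$. The analytic function $\Gamma(\nu)=E(v_\nu)$ is at least $\Gamma_0$, with equality exactly on $\cM$. By \cite{Lo} there is $\vartheta_0>0$ such that, near $\cM$,
\begin{equation}\label{loj}
|\nabla\Gamma|\gtrsim(\Gamma-\Gamma_0)^{1-\vartheta_0}.
\end{equation}
We let $\cN=\{\Gamma\le\Gamma_0+c_1\}$, with $c_1>0$ small and independent of $k$. We denote by $\Pi_\nu$ the orthogonal projection onto $Y\cap\nu^\perp$.

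\subsection{The ansatz and its parameters}

Let $\mathcal F$ be the bundle of orthonormal frames $(x,\mathbf e)$ of $(M,g)$, and let $\mathsf N$ be the north pole of $\Sn$. Given $O\in O(n+1)$ and $\rho>0$, put $p=O^{-1}\mathsf N$. Let $R_y$ be the small rotation, in the plane of these two points, that takes $\Phi_y(p)$ to $p$. We send the crown to $\RR^n$ by $OR_y$, followed by the stereographic projection from $\mathsf N$ and the dilation of ratio $\rho$.

We keep the notation $U_a$ for the resulting Euclidean bubbles, and call $\xi_a,\mu_a$ their centres and scales. Then $\xi_c=0$ and $\mu_c=\rho$. With $r_a=\rho+|\xi_a|+\mu_a$ and $\delta_j=\lambda+|p-p_j|$,
\begin{equation}\label{scales}
r_j\asymp\rho/\delta_j,\qquad\mu_j\asymp\rho d^2/\delta_j^2.
\end{equation}

\medskip\noindent\textbf{Type I.} The parameters are $y$ and $z=(x,\mathbf e,O,\rho)$. The base chart is that of $g$ at $(x,\mathbf e)$. All the indices $a$ are called \emph{bubbles}.

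\medskip\noindent\textbf{Type II.} The parameters are $y$, $\nu\in\cN$ and $z=(x,\mathbf e)$. We take $\rho=\lambda_0$, and we fix $O$ so that it sends $p_0$ to $\mathsf N$ and $\mathbf t_0$ to the first basis vector. Then $U_0$ has centre $0$ and scale $1$. For $j\ne0$ we have $r_j\asymp d/|j|$ and $\mu_j\asymp d^2/j^2$. The base chart is that of $\hat g=(v/U_0(0))^{2/\gamma}g$ at $x$, with the frame $\mathbf e$ rescaled. In this chart
\begin{equation}\label{vq}
v=U_0+Q_{\nu,z}(\xi)+O(|\xi|^3),
\end{equation}
where $Q_{\nu,z}$ is a quadratic form that depends smoothly on $(\nu,z)$. We set $W_0=v$, and call \emph{bubbles} the indices $a\ne0$.

\medskip

Fix a radial cutoff $\chi$, equal to $1$ for $|\xi|\le r_0$ and to $0$ for $|\xi|\ge2r_0$. For each bubble let
$$W_a=\chi\,\Lambda_a\,U_a(\xi_a+\Theta_a),\qquad e_a=L_gW_a-f(W_a),\qquad\omega_a=\omega(x_a,\mu_a).$$
The approximate solution is $\Psi=\sum_as_aW_a$. We set $R=\max r_a$ and $\Omega^2=\sum\omega_a^2$, both over the bubbles, and we only consider parameters with $R\le d^{1/n}$ and $\Omega\le d$. With $\theta_a=\mu_a+|\xi-\xi_a|$, Lemma \ref{charts} and \eqref{doub} give
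\begin{gather}
|W_a/U_a-1|\lesssim\omega(x,r_a+|\xi|),\label{WU}\\
|e_a|\lesssim\theta_a^{-2}\omega(x_a,\theta_a)U_a\lesssim\omega_a\,\mu_a^{1/2}\theta_a^{-\frac{n+3}2}.\label{ea}
\end{gather}

\subsection{Moving the parameters}\label{moving}

Let $\partial$ be the derivative in a unit direction of $\cY$. The maps $R_y\Phi_y$ fix $p$. By \eqref{Xy} their velocity field $X'$ is uniformly Lipschitz and satisfies $|X'|\lesssim\sqrt{d|\cdot-p|}$. Let $X$ be its image in $\RR^n$; in type II we add to $X$ the field $(\partial\rho/\rho)\xi$. Since $X'(p)=0$, we have $|DX|\lesssim1$ and $|X|\lesssim\rho+|\xi|$.

Set $\cD=\partial+X\cdot\nabla$. By \eqref{transp}, $|\cD U_a|\lesssim U_a$. Hence $|\partial\mu_a|+|\partial\xi_a-X(\xi_a)|\lesssim\mu_a$, and $|\partial\xi_a|\lesssim r_a$. In type I the bound on $X'$ also gives
\begin{equation}\label{speed}
|\partial\xi_j|\lesssim\mu_j\,d^{-3/2}(d+\delta_j)^{1/2}.
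\end{equation}
We cut $X$ off inside $\{|\xi|<r_0\}$ and regard it as a vector field on $M$. By Lemma \ref{charts}(iii), $|\cD W_a|\lesssim W_a$, and the bound \eqref{WU} also holds for $\cD(W_a/U_a)$. Furthermore
\begin{gather}
|\cD e_a|\lesssim\theta_a^{-2}\omega(x_a,\theta_a)\Big(1+\frac{|\partial\xi_a|}{\theta_a}\Big)U_a,\qquad|\cD e_a|\lesssim\omega'_a\,\mu_a^{1/2}\theta_a^{-\frac{n+3}2},\label{Dea}\\
\omega_a'=\omega_a+|\partial\xi_a|\min(\omega_a/\mu_a,\ \mu_a^2).\label{omp}
\end{gather}
The second entry of the minimum comes from the trivial bound $|\partial_{\xi_a}h_a|\lesssim\theta_a^2$.

In type II we also differentiate in $\nu$. We then identify the base charts through a smooth family of diffeomorphisms and conformal factors of $M$, and $\cD$ denotes $\partial_\nu$ after this identification. By smoothness,
\begin{equation}\label{Dnu}
|\cD(W_a/U_a)|\lesssim(r_a+|\xi|)^2,\qquad|\cD e_a|\lesssim U_a
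\end{equation}
for each bubble. A value of $\omega_a'$ for which the second bound in \eqref{Dea} holds is given in Section \ref{secII}. For both kinds of variation, $|\cD(v/U_0)|\lesssim(\rho+|\xi|)^2$. We write $\Omega'^2=\sum\omega_a'^2$.

\subsection{Kernel elements}

For a bubble $a$, let $Z_{a,0},\dots,Z_{a,n}$ be the functions $\mu_a\partial_{\mu_a}U_a$ and $\mu_a\partial_{\xi_a}U_a$, carried to $M$ in the same way as $U_a$. Put
$$\fK_{a,l}(\vp)=\int_MW_a^{2^*-2}Z_{a,l}\,\vp.$$
Let $\cK$ be the space of $\vp\in H^1(M)$ such that $\fK_{a,l}(\vp)=0$ for all $a,l$ and, in type II, $\Pi_\nu\vp=0$.

\section{Uniform estimates for the linear problems}\label{secL}

\subsection{The Hessian of the crown}

Let $\cE(y)$ be the energy of $\sum s_aU_a$ on the round sphere.

\begin{prop}\label{hess}
One can choose $\lambda\asymp d^2$ so that $\nabla\cE(0)=0$. Then $D^2\cE(y)=\ve(\mathcal H+o(1))$ for $\|y\|\le2d$, where $\mathcal H$ is a symmetric operator on $\cY$ with $\|\mathcal H\|+\|\mathcal H^{-1}\|\lesssim1$.
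\end{prop}

\begin{proof}
We have $\cE=(k+1)E_*-\sum_{a<b}s_as_b\int f(U_b)U_a-\int\cR(U)$. Each pair integral is a function of $\sigma=\sigma_{ab}$ alone. It equals $\kappa\sigma^{-\gamma}(1+O(\sigma^{-1}\ln\sigma))$ with $\kappa>0$, and this expansion can be differentiated twice in $\ln\sigma$. After the change of variables $\Phi_y$, Lemma \ref{elem}, \eqref{transp} and \eqref{basic} show that $\int\cR(U)$ is $O(\ve d)$ in $C^2$. With $b=(2\lambda)^\gamma$ we get, in $C^2$,
\begin{gather*}
\cE=(k+1)E_*+\kappa b\sum_j(1+\alpha_j)-\kappa2^\gamma b^2\ve^{-1}T(y)+o(\ve),\\
T(y)=\sum_{i<j}(1+\alpha_i)(1+\alpha_j)\Big(\frac d{|\Phi_y(p_i)-\Phi_y(p_j)|}\Big)^{n-2}.
\end{gather*}
Since $T(0)\asymp k$, the function $b\mapsto\cE(0)$ has a local maximum at some $b\asymp\ve$, which we choose. The crown is invariant under the dihedral group and under $O(n-1)$, so $\nabla\cE(0)=0$.

Let $t_{ij}=|\alpha_i|+|\alpha_j|+|\eta_i|+|\eta_j|+|\eta_i-\eta_j|/|p_i-p_j|$. Then $t_{ij}\lesssim\|y\|$ and $\sum|i-j|^{2-n}t_{ij}^2\lesssim\|y\|^2$. Hence $D^2T$ and $D^3T$ are bounded, and it remains to invert $D^2T(0)$.

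We use Fourier modes $e^{\sqrt{-1}j\vartheta}$, with $\vartheta\in d\mathbb Z\cap(-\pi,\pi]$. The norm has symbol comparable to $|\alpha|^2+(\vartheta^2+d^2)(|\beta|^2+|\tau|^2)$. Let $K(t)=(d/|2\sin\frac t2|)^{n-2}$. The block in $(\alpha,\beta)$ is the Hermitian matrix with diagonal entries $A_{11},A_{22}$ and off-diagonal entries $\pm\sqrt{-1}A_{12}$, where
\begin{gather*}
A_{11}=\sum_{j\ne0}K(jd)\cos j\vartheta,\qquad A_{12}=-\sum_{j\ne0}dK'(jd)\sin j\vartheta,\\
A_{22}=\sum_{j\ne0}d^2K''(jd)(1-\cos j\vartheta).
\end{gather*}
Let $\mathsf g(\vartheta)=\sum_{j\ge1}j^{-n}(1-\cos j\vartheta)$. By dominated convergence, uniformly in $\vartheta$,
$$A_{11}\to2\mathsf g'',\qquad\frac{A_{12}}\vartheta\to2(n-2)\frac{\mathsf g'}\vartheta,\qquad\frac{A_{22}}{\vartheta^2}\to2(n-1)(n-2)\frac{\mathsf g}{\vartheta^2}.$$
So we need $\big((n-2)\mathsf g'^2-(n-1)\mathsf g\mathsf g''\big)/\vartheta^2>0$ on $[0,\pi]$. This inequality also appears in \cite{MW}. From $|\sin j\vartheta|\le j\sin\vartheta$ and $n\ge7$ we see that $\mathsf g'>0>\mathsf g'''$ on $(0,\pi)$. Thus $(\mathsf g'^2-2\mathsf g\mathsf g'')'=-2\mathsf g\mathsf g'''>0$, and
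$$(n-2)\mathsf g'^2-(n-1)\mathsf g\mathsf g''=\tfrac{n-1}2(\mathsf g'^2-2\mathsf g\mathsf g'')+\tfrac{n-3}2\mathsf g'^2$$
is positive on $(0,\pi]$. It is at least $c\vartheta^2$ near $0$. At $\vartheta=0$ the mode $\beta$ is excluded from $\cY$, and $A_{11}\asymp1$.

The block in $\tau$ is the scalar
$$-2\gamma\sum_{j\ne0}\Big(\frac d{|p_j-p_0|}\Big)^n(\cos jd-\cos j\vartheta)=-4\gamma\big(\mathsf g(\vartheta)-\mathsf g(d)\big)+o(\vartheta^2+d^2).$$
Its modulus is comparable to $\vartheta^2+d^2$ unless $\vartheta=\pm d$, and these two modes are excluded from $\cY$.
\end{proof}

We write $\cY=\cY_+\oplus\cY_-$ for the splitting into the positive and negative spaces of $\mathcal H$.

\subsection{The linearized operator}

\begin{lemme}\label{orth}
Let $g_a$ be supported in the base chart, with $|g_a|\lesssim t_a\mu_a^{1/2}\theta_a^{-(n+3)/2}$. In type II we allow $|g_0|\lesssim t_0$ on $M$. Then
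$$\sum_{a\ne b}\Big|\int g_aL_g^{-1}g_b\Big|=o\Big(\sum t_a^2\Big),\qquad\Big\|\sum g_a\Big\|_{H^{-1}}^2\lesssim\sum t_a^2.$$
\end{lemme}

\begin{proof}
We have $|L_g^{-1}g_b|\lesssim t_b\mu_b^{1/2}\theta_b^{-(n-1)/2}$, so each integral is $O(t_at_b\sigma_{ab}^{-1/2})$. The off-diagonal part of the matrix $(\sigma_{ab}^{-1/2})$ has norm $O(d\ln k+d\sqrt k)$.
\end{proof}

The lemma applies to $e_a$, $\cD e_a$, $L_gW_a$ and $L_gZ_{a,l}$. In particular the $W_a$ and $Z_{a,l}$ are almost orthogonal, and the constraints that define $\cK$ are uniformly independent.

\begin{prop}\label{lin}
Let $\cL=E''(\Psi)$ and $\cL_a=E''(W_a)$.

(i) If $|\psi_a|\lesssim t_aW_a$ and $g_a=L_g\psi_a$ is as in Lemma \ref{orth}, then
$$\cL\Big(\sum\psi_a,\sum\psi_a\Big)=\sum\cL_a(\psi_a,\psi_a)+o\Big(\sum t_a^2\Big).$$

(ii) We have $\cK=\cK^+\oplus\cK^-$, where $\cK^-$ is spanned by the projections of the $W_a$ onto $\cK$, and $\pm\cL\ge c\|\cdot\|^2$ on $\cK^\pm$. In particular $\cL$ is uniformly invertible on $\cK$.
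\end{prop}

\begin{proof}
On $\Sn$ choose logarithmic cutoffs $\chi_j$, equal to $1$ within distance $d^{5/3}$ of $\Phi_y(p_j)$ and to $0$ beyond $d^{4/3}$, and a function $\chi_c$ with $\sum\chi_a^2=1$. Carry them to the base chart and make them constant for $|\xi|\ge r_0$. Let $\mathcal V$ be $1$ plus the image of the potential $\varrho^{-2}$ in the chart. By \eqref{hardy}, $\int\mathcal V\vp^2\lesssim\|\vp\|^2$. Since $|f'(s+t)-f'(s)|\lesssim|t|^{2^*-2}$, the pointwise bounds that precede \eqref{basic} give
\begin{equation}\label{ims}
\Big|f'(\Psi)-\sum\chi_a^2f'(W_a)\Big|+\sum(1-\chi_a)^2W_a^{2^*-2}+\sum|\nabla\chi_a|^2\le o(1)\mathcal V.
\end{equation}
The same bounds give $\sum_a\|\chi_a\sum_b\psi_b-\psi_a\|_{L^{2^*}}^2=o(\sum t_a^2)$. With Lemma \ref{orth} this proves (i).

Since $\cL_a(W_a,W_a)\le-c$, part (i) shows that $\cL$ is uniformly negative on $\cK^-$. Let $\cK^+=\{\vp\in\cK:\int f(W_a)\vp=0\text{ for all }a\}$. By \eqref{ims},
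$$\cL(\vp,\vp)=\sum\cL_a(\chi_a\vp,\chi_a\vp)+o(\|\vp\|^2),\qquad\sum\|\chi_a\vp\|^2=(1+o(1))\|\vp\|^2.$$
The non-degeneracy of a single bubble (see e.g.\ \cite{EPV,RV}) gives, for all $\psi\in H^1(M)$,
$$\cL_a(\psi,\psi)\ge c\|\psi\|^2-C\Big(\int f(W_a)\psi\Big)^2-C\sum_l\fK_{a,l}(\psi)^2.$$
By the choice of $Y$ the same holds for $v$, with $\Pi_\nu$ in place of the $\fK_{a,l}$. Take $\psi=\chi_a\vp$ with $\vp\in\cK^+$. By the Cauchy--Schwarz inequality and \eqref{ims}, the negative terms add up to $o(\|\vp\|^2)$. So $\cL$ is uniformly positive on $\cK^+$, and counting dimensions gives (ii).
\end{proof}

\section{The nonlinear problem}\label{secNL}

\subsection{Solving \eqref{Y} up to kernel elements}

We look for $u=\Psi+\vp$ subject to
\begin{equation}\label{constr}
\fK_{a,l}(\vp)=0\ \text{ for all }a,l,\qquad\text{and }\ \Pi_\nu(u-v)=0\ \text{ in type II}.
\end{equation}
In type II we put $\tilde E(u)=E(u)-E'(v)(u-v)$. It agrees with $E$ under \eqref{constr}, and $v$ is an exact critical point of $\tilde E$, so we set $e_0=0$ in that case. In type I we put $\tilde E=E$. In both cases
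\begin{equation}\label{expE}
\tilde E(\Psi+\vp)=\tilde E(\Psi)+\frac12\|\vp\|^2+\int\vp\sum s_ae_a-\int G(W,\vp).
\end{equation}

\begin{prop}\label{red}
In a fixed small ball of $H^1(M)$ there is a unique $\vp$ satisfying \eqref{constr} such that $E'(\Psi+\vp)$ vanishes on $\cK$. It is $C^1$ in the parameters. If $\mathbf c$ is the vector of Lagrange multipliers of $\tilde E$, then $\|\vp\|+|\mathbf c|\lesssim\Omega+\fb$. At a critical point of
$$J=E(\Psi+\vp),$$
the function $\Psi+\vp$ is a sign-changing solution of \eqref{Y} with energy $kE_*+O(1)$.
\end{prop}

\begin{proof}
By Lemmas \ref{elem} and \ref{orth}, \eqref{basic} and \eqref{ea}, we have $\|\tilde E'(\Psi)\|\lesssim\Omega+\fb$. In type II, $|\Pi_\nu(\Psi-v)|\lesssim\ve\le\fb$. The map $E''$ is uniformly H\"older continuous. So Proposition \ref{lin} and the contraction principle give $\vp$ and the estimates.

Consider a critical point of $J$. Rotations and $\cY$ together produce all variations of the ring. Hence $J$ is critical with respect to $\rho$, to each $(\xi_j,\mu_j)$, and to $x$ with the other parameters fixed in the chart. At fixed $\nu$, every such variation satisfies
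$$0=\partial J=\sum\mathbf c_{b,l}\big(\fK_{b,l}(\partial\Psi)-(\partial\fK_{b,l})(\vp)\big).$$
Let $\mathbf c'$ collect the multipliers of the ring and $\mathbf c''$ those of the central bubble. Varying one bubble of the ring at unit speed relative to its scale gives an invertible diagonal block, and off-diagonal entries $O(\ve_{ab})$. Thus $|\mathbf c'|\lesssim\sqrt k\,\ve|\mathbf c''|$. Varying $\rho$ and $x$ at speed $\rho$ gives an invertible block on $\mathbf c''$, and entries $O(d^{-2})$ on $\mathbf c'$ because $\rho/\mu_j\lesssim d^{-2}$. Thus $|\mathbf c''|\lesssim\sqrt k\,d^{-2}|\mathbf c'|$. As $k\ve d^{-2}\to0$, we get $\mathbf c'=\mathbf c''=0$.

In type II, $E'(u)$ now factors through $\Pi_\nu$. The map $\dot\nu\mapsto\Pi_\nu\partial_{\dot\nu}v$ is invertible and $u-v$ is $o(1)$ in $L^2$, so $\nabla_\nu J=0$ forces $E'(u)=0$. Finally $\|\vp\|=o(1)$, and both $\Psi_+$ and $\Psi_-$ are bounded below in $L^{2^*}$. So $u$ changes sign. The value of the energy follows from \eqref{EPsi} below.
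\end{proof}

The same reduction applies on $\Sn$, with $W_a=U_a$ and $\Omega=0$. We call $V_y$ the resulting function and $J_0(y)$ its energy.

\begin{prop}\label{sphere}
We have $J_0=\cE+O(\fb^2)$ in $C^1$ and $D^2J_0=\ve(\mathcal H+o(1))$. Hence $J_0$ has a unique critical point $y_*$, and $\|y_*\|\lesssim d^{3-2/n}$. The function $V_{y_*}$ is a sign-changing solution on $\Sn$.
\end{prop}

\begin{proof}
Write $\vp=\tilde\vp\circ\Phi_y^{-1}$ and change variables by $\Phi_y$. Then $J_0-\cE$ is the critical value in $(\tilde\vp,\mathbf c)$ of
$$\mathcal S(y,\tilde\vp,\mathbf c)=\frac12\|\vp\|^2-\int G(U,\vp)-\sum\mathbf c_{a,l}\fK_{a,l}(\vp),$$
which is a $C^2$ function. At the critical point, Lemma \ref{elem} and \eqref{transp}--\eqref{hardy} give
$$|\mathcal S|+|\mathcal S_y|\lesssim\fb^2,\qquad|\mathcal S_{yy}|\lesssim\fb^2+\ve d,\qquad|\mathcal S_{y\tilde\vp}|+|\mathcal S_{y\mathbf c}|\lesssim\fb.$$
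The Hessian in $(\tilde\vp,\mathbf c)$ is uniformly invertible, so $D^2(J_0-\cE)=O(\ve d)$. Proposition \ref{hess} gives the claims on $y_*$. The reduced energy is conformally invariant, so $y_*$ is critical with respect to all centres and scales. We conclude as in Proposition \ref{red}.
\end{proof}

\subsection{A critical point lemma}

\begin{lemme}\label{top}
Let $\mathsf B$ be a compact manifold with corners, $\mathsf Z$ a manifold and $J\in C^1(\mathsf B\times\mathsf Z)$. Assume that $\nabla_{\mathsf B}J$ points strictly outward on a union $\mathsf B^+$ of faces, and strictly inward on the other faces. Let $\mathsf D$ be a cycle that is non-zero in $H_*(\mathsf B,\mathsf B^+;\mathbb Z_2)$. Assume that $J>\ell$ on $\mathsf D\times\{z_0\}$ and that $\{\nabla_{\mathsf B}J=0,\ J\ge\ell\}$ is compact. Then $J$ has a critical point.
\end{lemme}

\begin{proof}
Suppose not. A partition of unity gives a locally Lipschitz vector field along which $J$ increases strictly on $\{J\ge\ell\}$, which points like $\nabla_{\mathsf B}J$ on the faces, and whose $\mathsf Z$-component has compact support. Trajectories from $\mathsf D\times\{z_0\}$ stay in a compact set, so they reach $\mathsf B^+$ in finite time. By transversality the exit time is continuous. Projecting to $\mathsf B$ deforms $\mathsf D$ into $\mathsf B^+$, a contradiction.
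\end{proof}

\section{Expansion of the reduced energy}\label{secE}

Let
$$I=\sum_{a\ne b}\ve_{ab}\,\omega(x,r_a+r_b)+\ve d\,\omega(x,R),$$
where the sum is over the bubbles. In type II let $P(\nu,z)=-Q_{\nu,z}(1,0,\dots,0)$.

\begin{prop}\label{expansion}
There is $\mathfrak t$ with $0<\mathfrak t\lesssim\ve d^2$, depending only on $k$, such that
\begin{align*}
J&=\cE(y)-\mathcal G+O(I+\fb^2)&&\text{in type I},\\
J&=\cE(y)+\Gamma(\nu)-E_*+\mathfrak tP(\nu,z)-\mathcal G+O(I+\ve d^{5/2})&&\text{in type II},
\end{align*}
where $c\,\Omega^2-C\sum\mu_a^{2m+2}\le\mathcal G\le C\Omega^2$, the sum being over the bubbles. In type I,
\begin{equation}\label{grad}
|\nabla_y(J-\cE)|\lesssim(\Omega'+\Omega+\fb)(\Omega+\fb)+I,
\end{equation}
where $\Omega'$ is taken in the worst direction. In type II the same bound, with $\ve d^2$ added, holds for $\nabla_y(J-\cE)$ and for $\nabla_\nu(J-\Gamma)$.
\end{prop}

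\begin{proof}
\textbf{Step 1: the interactions.} Order the indices, with $0$ first in type II. Then
\begin{equation}\label{EPsi}
\tilde E(\Psi)=\sum_aE(W_a)-\sum_{a<b}s_as_b\int f(W_b)W_a+\sum_{a<b}s_as_b\int e_aW_b-\int\cR(W).
\end{equation}
We compare this with the same formula for $\cE(y)$, read in $\RR^n$.

For two bubbles, \eqref{WU} shows that $\int f(W_b)W_a$ differs from its Euclidean value by
$$O\Big(\int U_b^{2^*-1}U_a\,\omega(x,r_a+r_b+|\xi|)\Big)=O\big(\ve_{ab}\,\omega(x,r_a+r_b)\big).$$
By \eqref{ea}, $\int e_aW_b$ obeys the same bound. In both integrals the region $|\xi|\gg r_a+r_b$ is controlled by \eqref{doub}, since $m+1<n-2$.

In type I, Lemma \ref{elem} and \eqref{basic} show that $\int\cR(W)-\int\cR(U)$ is $O\big(\int\fR\,\omega(x,R+|\xi|)\big)=O(\ve d\,\omega(x,R))$. In type II the relative errors are $O((d+|\xi|)^2)$, and $\fR\lesssim(d/|\xi|)^{n+2}$ for $|\xi|\ge Cd$. The same difference is then $O(\ve d^3)$.

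In type II, \eqref{vq} gives a constant $\kappa'>0$ with
$$\sum_{b\neq0}s_b\Big(\int f(W_b)v-\int f(U_b)U_0\Big)=\kappa'\sum_{j\ne0}\mu_j^\gamma Q_{\nu,z}(\xi_j)+O(I+\ve d^3).$$
At $y=0$ the $\xi_j$ lie on the first axis. Passing to $\|y\|\le2d$ changes $\xi_j$ by $O(dr_j)$ and $\mu_j$ by $O(d\mu_j)$. So this term contributes $\mathfrak tP+O(I+\ve d^3)$, where $\mathfrak t=\kappa'\sum\mu_j^\gamma|\xi_j|^2$ is computed at $y=0$.

To differentiate these integrals we apply $\cD$ under the integral sign. By Section \ref{moving} and Lemma \ref{elem}, the errors obey the same bounds. The terms that involve $v$ or a derivative in $\nu$ are $O(\ve d^2)$. For $\int(\cD e_a)W_b$ we use the first bound in \eqref{Dea}, the bound $|\partial\xi_a|\lesssim r_a$ and the monotonicity of $\omega(x_a,\theta)/\theta$.

\textbf{Step 2: the quadratic term.} By Lemma \ref{gain} in the Appendix, $E(W_a)=E_*+O(\omega_a^2)$. By \eqref{expE} and Proposition \ref{red}, $J=\tilde E(\Psi)+O(\Omega^2+\fb^2)$. This gives the upper bound on $\mathcal G$.

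For the lower bound, note that up to $o(\Omega^2)+O(\fb^2)$ the quantity $J-\tilde E(\Psi)$ is the critical value on $\cK$ of $\vp\mapsto\tilde E'(\Psi)\vp+\frac12\cL(\vp,\vp)$. By Proposition \ref{lin}(ii), this critical value is at most the maximum over any translate of $\cK^-$. We test with the projection onto $\cK$ of $\sum s_a\psi_a+\sum t_aW_a$, where the $\psi_a$ are given by Lemma \ref{gain}. The projection changes this function by $o(\Omega+|t|)$. By Lemma \ref{orth} and Proposition \ref{lin}(i), its value is at most
$$\sum_a\Big(\int e_a\psi_a+\frac12\cL_a(\psi_a,\psi_a)\Big)-c|t|^2+O\big(\fb(\Omega+|t|)\big)+o(\Omega^2+|t|^2).$$
We maximize in $t$, add $\sum(E(W_a)-E_*)$ and use \eqref{gaineq}. This gives the lower bound on $\mathcal G$.

\textbf{Step 3: the gradient.} As in Proposition \ref{sphere}, we write $\vp$ in the variables transported by the flow of $X$, or by the identification of the charts when $\nu$ varies. The derivative of $J$ is then the partial derivative of \eqref{expE} minus the constraint terms, with the transported $\vp$ and $\mathbf c$ held fixed.

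Since $X$ is uniformly Lipschitz, $\|\vp\|^2$ contributes $O(\|\vp\|^2)$. By \eqref{Dea} and Lemma \ref{orth}, the term in $e_a$ contributes $O((\Omega+\Omega')\|\vp\|)$. By Lemma \ref{elem}, \eqref{basic} and \eqref{hardy}, the term in $G$ contributes $O(\fb\|\vp\|+\|\vp\|^2)$, and the constraints contribute $O(|\mathbf c|(\|\vp\|+\ve))$. Finally $|\partial E(W_a)|\lesssim\omega_a\omega_a'$ by Lemma \ref{gain}. With Step 1 this proves \eqref{grad}.
\end{proof}

\section{Proof of the theorems when $\cZ$ is empty}\label{secI}

Assume that $\cZ=\emptyset$, so that $n\ge9$ and $\omega_a\gtrsim\mu_a^m$. We use type I. Let $\mathsf B$ be the product of the closed balls of radius $d^{3/2}$ in $\cY_+$ and $\cY_-$. Let $\mathsf Z$ be the set of $z$ such that, at $y=0$,
\begin{equation}\label{wallI}
\Omega^2<\ve d^{3-\frac3n}
\end{equation}
and $R<r_0$. By \eqref{speed}, each bubble moves by $O(\mu_a)$ as $y$ ranges over $\mathsf B$. So $\Omega$ changes by a bounded factor.

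\medskip\noindent\textbf{Step 1: estimates on $\mathsf B\times\mathsf Z$.} Since $2m\le n-5$, \eqref{wallI} gives $\max\mu_a\lesssim d^{1+5/n}$. By \eqref{scales}, $R\lesssim d^{-1}\max\mu_a\lesssim d^{5/n}$. So the previous sections apply, the condition $R<r_0$ is never saturated, and $\mathcal G\ge c\,\Omega^2$.

If $\delta_j\ge d/4$, then $\omega(x,r_j)\lesssim\delta_j^{-m}\omega_c$ by \eqref{doub} and \eqref{scales}. At most one index has $\delta_j<d/4$, and for it $\omega(x,r_j)\lesssim(r_j/\mu_j)^m\omega_j\lesssim d^{-m}\omega_j$. Summing, and using $2m\le n-5$ again,
\begin{equation}\label{Ibound}
I\lesssim\ve d^{-m}\Omega\lesssim\ve d^{3-\frac3{2n}}.
\end{equation}

By \eqref{speed} and \eqref{omp}, $\Omega'^2\lesssim\omega_c^2+d^{-3}\sum_j(d+\delta_j)\omega_j^2$. When $\delta_j\ge d^{7/n}$ we use
$$\omega_j\lesssim(\mu_j/r_j)^2\omega(x,r_j)\lesssim d^4\delta_j^{-m-2}\omega_c.$$
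There are $O(t/d)$ indices with $\delta_j\le t$. So these indices contribute $O(d^7d^{-7(2m+2)/n}\omega_c^2)=O(d^{7/n}\omega_c^2)$ to the sum, and $\Omega'^2\lesssim d^{7/n-3}\Omega^2$. By \eqref{grad},
$$|\nabla_y(J-\cE)|\lesssim\ve d^{\frac32+\frac1{2n}}=o(\ve d^{3/2}).$$
With Proposition \ref{hess}, this shows that $\nabla_yJ$ points outward on the face $\mathsf B^+=\{\|y_+\|=d^{3/2}\}$ and inward on the other face.

Near the points where \eqref{wallI} is an equality, the term $\mathcal G$ dominates $I$, $\fb^2$ and $\cE(y)-\cE(0)=O(\ve d^3)$. There, Propositions \ref{sphere} and \ref{expansion} give
\begin{equation}\label{low}
J\le J_0(y_*)-c\,\ve d^{3-\frac3n}.
\end{equation}

\medskip\noindent\textbf{Step 2: the limit $\rho\to0$.} Fix $k$; constants may now depend on it. Let $V$ be the image of $V_y$ in the base chart. As $V_y$ is bounded in $C^2(\Sn)$, we have $|V|+(\rho+|\xi|)|\nabla V|\lesssim U_c$. Since $n>6$ and $h=O(|\xi|^2)$, the function $\chi V$ solves the problem of Proposition \ref{red} up to an error $O(\rho^2)$. Hence $\|\Psi+\vp-\chi V\|\lesssim\rho^2$ and the multipliers converge. It follows that $J\to J_0$ and $\nabla_yJ\to\nabla J_0$ uniformly as $\rho\to0$.

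Moreover $\|E'(\chi V)\|\lesssim\|y-y_*\|+\rho^2$. Expanding $E(\chi V)$ to first order in $h$, we get
\begin{equation}\label{first}
J=J_0(y)+\rho^2\mathcal T(y,x,\mathbf e,O)+O(\rho^2\|y-y_*\|)+o(\rho^2).
\end{equation}
Here $\mathcal T$ is continuous. It is the first variation of the Euclidean energy of $V$, taken at $\rho=1$, in the direction of the quadratic part $-\frac13\cW_{iajb}(x)\xi^a\xi^b$ of $h$.

The map $O\mapsto OR_{y_*}$ is $C^1$-close to the identity, so it is onto. As $\cW\not\equiv0$, Lemma \ref{stress} gives $(x,\mathbf e,O)$ with $\mathcal T(y_*,x,\mathbf e,O)>0$. Let $\mathsf D=\{y\in\mathsf B:y_-=(y_*)_-\}$. On $\mathsf D$ we have $J_0(y)\ge J_0(y_*)+c\|y-y_*\|^2$. So for $\rho$ small and $z_0=(x,\mathbf e,O,\rho)$, \eqref{first} gives a number $\ell>J_0(y_*)$ such that $J>\ell$ on $\mathsf D\times\{z_0\}$.

\medskip\noindent\textbf{Step 3: conclusion.} By \eqref{low}, the set $\{\nabla_yJ=0,\ J\ge\ell\}$ stays away from the boundary given by \eqref{wallI}. It also stays away from $\rho=0$, because $y_*$ is the only critical point of $J_0$ and $\ell>J_0(y_*)$. So it is compact. Lemma \ref{top} and Proposition \ref{red} give a sign-changing solution of energy $kE_*+O(1)$ for every large $k$. \qed

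\section{Proof of the theorems when $\cZ$ is not empty}\label{secII}

We use type II. Note that $\ve d^2=d^n$. The cases that remain are:
\begin{itemize}
\item[(a)] $n\in\{7,8\}$, or $g$ is locally conformally flat;
\item[(b)] $n=10$ and $\cZ\ne\emptyset$;
\item[(c)] $n\ge9$ is odd and $\cZ\ne\emptyset$.
\end{itemize}

\subsection{The Weyl tensor along the cluster}

For $z=(x,\mathbf e)$ let
\begin{equation}\label{defN}
N(z)=\sum_{j=0}^{m-2}\sum_{l=0}^nd^{4+2j+l}\,\big|\nabla_{\mathbf e_1}^l\nabla^j\cW(x)\big|+d^{2m+2}.
\end{equation}
Let $x(s)=\exp_x(s\mathbf e_1)$. By \eqref{om} and Taylor's formula, for $|s|\lesssim d$ the quantity $\omega(x(s),d^2)$ is comparable to $d^{2m+2}$ plus the norm of a vector-valued polynomial of degree at most $n$ in $s/d$. The coefficients of this polynomial are the terms of \eqref{defN}, up to constants.

Every $x_a$ lies within $O(d^2)$ of a point $x(s)$ with $|s|\lesssim d$. The points $x_1,\dots,x_{n+1}$ are at mutual distances $\asymp d$ and their bubbles have scales $\asymp d^2$. By \eqref{doub} and the equivalence of norms on polynomials,
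\begin{equation}\label{OmN}
\omega_c\lesssim N,\qquad\omega_j\lesssim|j|^{-4}N,\qquad\Omega\asymp N,
\end{equation}
uniformly in $y$ and in $\nu$ near $\cN$. We also have $I\lesssim\ve\,\omega(x,d)\lesssim d^n$ and $\sum\mu_a^{2m+2}\lesssim d^{4m+4}$.

For variations of $y$, \eqref{omp} and $|\partial\xi_j|\lesssim d/|j|$ give
\begin{equation}\label{Omy}
\Omega'\lesssim\min(N/d,\ N+d^5).
\end{equation}
For variations of $\nu$ we interpolate. The tensor $h_a$ and its first derivatives are smooth in $\nu$, uniformly in $k$, and their bounds hold on a fixed neighbourhood of $\cN$. A derivative in $\nu$ is therefore controlled by the power $1-\varsigma$ of these bounds, for any $\varsigma>0$. The numbers $\omega_a$ are bounded below by a fixed power of $d$. So for each $\varsigma>0$, \eqref{Dea} holds with
\begin{equation}\label{Omnu}
\Omega'\le C_\varsigma\,d^{-\varsigma}N.
\end{equation}

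We take $\mathsf Z=\mathcal F$ in case (a), and $\mathsf Z=\{N<\eta d^{n/2}\}$ otherwise. The constant $\eta$ will be large in case (b) and small in case (c). Let $\mathsf B$ be the product of $\cN$ and of the closed balls of radius $d$ in $\cY_\pm$. In case (a) we have $N\lesssim d^4$ if $n\le8$, and $N=d^{2m+2}=o(d^{n/2})$ if $n\ge9$. In all cases $N\lesssim d^{n/2}$ on $\mathsf Z$.

By \eqref{grad} and \eqref{Omy},
\begin{equation}\label{gy}
|\nabla_y(J-\cE)|\le\begin{cases}o(\ve d)&\text{in cases (a) and (b)},\\ (C\eta^2+o(1))\,\ve d&\text{in case (c)},\end{cases}
\end{equation}
with $C$ independent of $\eta$. By \eqref{Omnu}, $|\nabla_\nu(J-\Gamma)|\lesssim d^{n-\varsigma}$. So the boundary conditions of Lemma \ref{top} hold, and $\mathsf B^+$ is the union of the faces $\|y_+\|=d$ and $\nu\in\partial\cN$.

Choose $\varsigma<n\vartheta_0$. At a point where $\nabla_{\mathsf B}J=0$, \eqref{loj} and Proposition \ref{hess} give
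\begin{equation}\label{crit}
\Gamma(\nu)-\Gamma_0=o(d^n),\qquad|\cE(y)-\cE(0)|\le\begin{cases}o(d^n)&\text{in cases (a) and (b)},\\(C\eta^4+o(1))d^n&\text{in case (c)}.\end{cases}
\end{equation}

\subsection{End of the proofs}

In case (a) the manifold $\mathsf Z$ is compact. Lemma \ref{top} applies with $\mathsf D=\{y_-=0\}$ and any sufficiently low level $\ell$.

In cases (b) and (c) we have $n\ge9$. Then $d^4|\cW(x)|\le N$ gives $\omega(x,d)=o(d^2)$, and $d^{4m+4}=o(d^n)$. With $J_*=\cE(0)+\Gamma_0-E_*$, Proposition \ref{expansion} becomes
\begin{equation}\label{final}
J=J_*+\big(\cE(y)-\cE(0)\big)+\big(\Gamma(\nu)-\Gamma_0\big)+\mathfrak tP(\nu,z)-\mathcal G+o(d^n),
\end{equation}
where $cN^2-o(d^n)\le\mathcal G\le CN^2$. Recall that $\cE(y)\ge\cE(0)$ when $y_-=0$.

\medskip\noindent\textbf{Case (b).} Let $z_0$ be a frame at a point of $\cZ$. Then $N(z_0)\lesssim d^5=d^{n/2}$. So $J\ge J_*-Cd^n$ on $\mathsf D\times\{z_0\}$, where $\mathsf D=\{y_-=0\}$ and $C$ does not depend on $\eta$. At a point near $\partial\mathsf Z$ where $\nabla_{\mathsf B}J=0$, \eqref{crit} and \eqref{final} give $J\le J_*+(C-c\eta^2)d^n$. For $\eta$ large, Lemma \ref{top} applies.

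\medskip\noindent\textbf{Case (c).} Let $\mathcal F_0$ be the set of frames at which every term of the double sum in \eqref{defN} with $4+2j+l<\frac n2$ vanishes. This set is compact and does not depend on $k$. It contains the frames over $\cZ$, because $4+2j+l<\frac n2$ implies $j+l\le m-2$. Since $n$ is odd, no term has $4+2j+l=\frac n2$. Hence
\begin{equation}\label{sharp}
N=o(d^{n/2})\ \text{ on }\mathcal F_0,\qquad\sup_{z\in\mathsf Z}\operatorname{dist}(z,\mathcal F_0)\to0\ \text{ as }k\to\infty.
\end{equation}
Let $P_0=P(\nu_0,z_0)$ be the maximum of $P$ on $\cM\times\mathcal F_0$. Consider a point near $\partial\mathsf Z$ where $\nabla_{\mathsf B}J=0$. By \eqref{crit} and \eqref{sharp}, $P(\nu,z)\le P_0+o(1)$ there. So \eqref{final} gives, for $\eta$ small and fixed,
$$J\le J_*+\mathfrak tP_0+\big(C\eta^4-c\eta^2+o(1)\big)d^n\le J_*+\mathfrak tP_0-\tfrac c2\eta^2d^n.$$

Choose a neighbourhood of $\nu_0$, independent of $k$, on which $\mathfrak t(P_0-P(\cdot,z_0))\le\frac c8\eta^2d^n$. Let $\Delta$ be a disc in it given by Lemma \ref{cycle}. Decrease $c_1$ so that $\partial\Delta$ does not meet $\cN$; the constants above are unaffected. Then $\Delta\cap\cN$ is non-zero in $H_*(\cN,\partial\cN;\mathbb Z_2)$, since it meets a cycle of $\cM$ an odd number of times. So
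$$\mathsf D=\{y_-=0,\ \nu\in\Delta\cap\cN\}$$
is non-zero in $H_*(\mathsf B,\mathsf B^+;\mathbb Z_2)$. By \eqref{final} and \eqref{sharp}, on $\mathsf D\times\{z_0\}$ we have
$$J>\ell:=J_*+\mathfrak tP_0-\tfrac c4\eta^2d^n.$$
Lemma \ref{top} applies.

\medskip

In each case Proposition \ref{red} gives a sign-changing solution of energy $kE_*+O(1)$ for every large $k$. A solution satisfies $\int|u|^{2^*}=nE(u)$. With Section \ref{secI}, this proves Theorems \ref{th1} and \ref{th2}. \qed

\medskip

When $n$ is even, the terms of \eqref{defN} with $4+2j+l=\frac n2$ have the same order as the term $\mathfrak tP$, and \eqref{sharp} fails. For $n\le10$ the bound $\Omega'\lesssim N+d^5$ lets us take $\eta$ large instead. For even $n\ge12$ it does not, and this is why that case is left open.

\appendix
\section{Technical results}

\begin{proof}[Proof of Lemma \ref{charts}]
(i) Rescale by $r$. The tensor becomes $H(r\,\cdot)+O(r^{m+1})$ in every $C^l$ norm, and $|H(r\,\cdot)|\lesssim r^2$. Its Weyl tensor is the linearized Weyl tensor of $H(r\,\cdot)$, up to $O(|H(r\,\cdot)|^2+r^{m+1})$. So it suffices to show that the linearized Weyl tensor is injective on trace-free polynomials $H$ with $H\xi=0$ that are homogeneous of degree $j\ge2$ (compare \cite{Br1}).

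If it vanishes, then $H_{il}=\partial_iX_l+\partial_lX_i-\psi\delta_{il}$, with $X$ a homogeneous polynomial field and $\psi=\frac2n\operatorname{div}X$. The condition $H\xi=0$ reads $\nabla(\xi\cdot X)+jX=\psi\xi$. Contracting with $\xi$ gives $(2j+2)\,\xi\cdot X=|\xi|^2\psi$. Taking the divergence then gives
$$\sum_i\partial_i^2(|\xi|^2\psi)=(2j+2)\big(n+j-\tfrac{jn}2\big)\psi.$$
On homogeneous polynomials of degree $j$, the operator on the left has eigenvalues at least $2n+4j$. The coefficient on the right is at most $12$. So $\psi=0$, and then $X=0$.

(ii) After rescaling by $r$, the base metric is $O(\omega(x,r))$-close to the flat metric in every $C^l$ norm. The construction of the secondary chart is smooth in the metric and trivial for the flat one.

(iii) Let $\phi$ be a function with bounded derivatives of all orders. On a ball of radius $r$, and for every $l'$, we have $|D^l\phi|\lesssim r^{-l}(\sup|\phi|+r^{l'})$. We apply this jointly in the variable and the centre, and use $\omega(x,r)\ge r^{m+1}$.
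\end{proof}

\begin{lemme}\label{gain}
For each bubble, $|E(W_a)-E_*|+|\int e_aW_a|\lesssim\omega_a^2$ and $|\partial E(W_a)|\lesssim\omega_a\omega_a'$. There is a smooth function $\psi_a$, supported where $\theta_a\lesssim\mu_a$, such that $\mu_a^l|D^l\psi_a|\lesssim\omega_aU_a$ for $l\le2$, such that $\fK_{a,l}(\psi_a)$ and $\int f(W_a)\psi_a$ are $o(\omega_a)$, and such that
\begin{equation}\label{gaineq}
E(W_a)+\int e_a\psi_a+\frac12\cL_a(\psi_a,\psi_a)\le E_*-c\,\omega_a^2+C\mu_a^{2m+2}.
\end{equation}
\end{lemme}

\begin{proof}
Estimates of this kind go back to \cite{Br1}; here is a short proof. Work in the secondary chart and rescale to $\mu_a=1$. The bubble $U$ defines the round metric, which is Einstein. So the first variations of $\|U\|^2$ and of $\int U^{2^*}$ vanish for every compactly supported trace-free perturbation of the metric. The second-order terms are bounded by $\int((1+|\xi|)^{-2}|h|^2+|Dh|^2)U^2$, which converges for tensors that grow like $|\xi|^{m+1}$, because $m+1<\gamma$. The cutoff and the trace of $h_a$ contribute $O(\mu_a^{n-2})$. This gives the first two estimates.

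Let $H\ne0$ be a trace-free polynomial of degree at most $m$, with $H\xi=0$ and $H=O(|\xi|^2)$. It defines an $H^1$ tensor on $\Sn$. Split it into a transverse trace-free part $H^{TT}$, a Lie derivative and a conformal part. By the proof of Lemma \ref{charts}, $H^{TT}\ne0$.

The Hessian of the normalized total scalar curvature at the round metric is diagonal for this splitting. It is negative definite on transverse trace-free tensors. It vanishes on Lie derivatives, and on conformal factors that are constants or first spherical harmonics \cite[Chapter 4.G]{Be}. We can therefore choose $\psi_H$, linear in $H$ and orthogonal to $U$ and to its derivatives in centre and scale, that cancels the rest of the conformal part. The second variation of the energy in the direction $(H,\psi_H)$ is then at most $-c|H|^2$.

The polynomials $H$ form a finite-dimensional space. By density we may thus take $\psi_H\in C_c^\infty(\RR^n)$, still linear in $H$ and with the same orthogonality. We apply this to the Taylor polynomial of the rescaled $h_a$. By Lemma \ref{charts}(i), $|H|+\mu_a^{m+1}\asymp\omega_a$. The remaining terms are $O(\mu_a^{m+1}\omega_a)+o(\omega_a^2)$, and \eqref{gaineq} follows.
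\end{proof}

\begin{lemme}\label{stress}
Let $V$ be a sign-changing solution of \eqref{Y} on $\Sn$, and let $A\ne0$ be an algebraic Weyl tensor on $\RR^n$. In some stereographic projection, and after a rotation, the first variation of the energy of $V$ in the direction $H_{ij}=A_{iajb}\xi^a\xi^b$ is positive.
\end{lemme}

\begin{proof}
The first variation in a trace-free direction $h$ is $\int h_{ij}\Sigma_{ij}$, where $\Sigma$ is the trace-free part of
$$c_n\Big(V\nabla^2V-\frac n{n-2}\nabla V\otimes\nabla V\Big).$$
This pairing is conformally invariant. The tensor $\Sigma$ is divergence-free, because $V$ is a solution, and it is $O(|\xi|^{-2n})$. Translating the origin changes $H$ by a conformal Lie derivative, so it does not change the pairing.

The space of Weyl tensors is a non-trivial irreducible representation of $O(n)$. So the pairing has mean zero over rotations. If the lemma fails, the pairing therefore vanishes for every Weyl tensor $A$ and every pole. Fix one Euclidean chart and take the pole at a point $w$. After an inversion we get
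$$0=\int\Sigma_{ij}(\xi)A_{iajb}\frac{(\xi-w)^a(\xi-w)^b}{|\xi-w|^4}\,d\xi=-\frac12\big(\Sigma_{ij}*A_{iajb}\partial_a\partial_b\ln|\cdot|\big)(w).$$
Taking Fourier transforms, $A_{iajb}\zeta^a\zeta^b\hat\Sigma_{ij}(\zeta)=0$ for all $A$ and all $\zeta\ne0$. The tensor $\hat\Sigma(\zeta)$ is trace-free and annihilates $\zeta$. As $n\ge4$, every real symmetric tensor with these two properties has the form $A_{iajb}\zeta^a\zeta^b$. Hence $\Sigma=0$.

This says that the Hessian of $|V|^{-1/\gamma}$ is a multiple of the identity wherever $V\ne0$. So $|V|^{-1/\gamma}$ is a quadratic polynomial on each nodal domain. It cannot then tend to infinity at a zero of $V$, a contradiction.
\end{proof}

\begin{lemme}\label{cycle}
Every neighbourhood of a point of $\cM$ contains a closed disc $\Delta$ such that $\partial\Delta\cap\cM=\emptyset$, and such that $\Delta$ has odd intersection number with a $\mathbb Z_2$-cycle supported in $\cM$.
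\end{lemme}

\begin{proof}
The set $\cM$ is the compact zero set of the analytic function $\Gamma-\Gamma_0$. By \cite{WB} there is a finite filtration $\cM=A_0\supset A_1\supset\cdots$ by compact analytic sets such that $A_i\setminus A_{i+1}$ is a manifold of dimension $\dim A_i$. Let $i$ be the first index for which $A_i\setminus A_{i+1}$ meets the given open neighbourhood. Near a point of this intersection, $\cM$ coincides with $A_i$ and is a manifold. Let $\Delta$ be a small normal disc at that point. By \cite{BH}, $A_i$ carries a fundamental class with coefficients in $\mathbb Z_2$, and $\Delta$ meets it once and transversally.
\end{proof}

\end{document}
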